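# Strong asymptotic freeness of the eigenvectors of Wigner and sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the matrix of all the eigenvectors of a Wigner matrix, and the matrices of left and right singular vectors of a rectangular matrix with independent entries. We prove that, in any noncommutative polynomial with deterministic matrices, they produce the same limiting matrix elements as Haar matrices and no additional outlier. In particular, the eigenvector matrix of a complex Wigner matrix converges strongly to a free Haar unitary. The entries need neither a density nor Gaussian third and fourth moments. As an application, we study Information-Plus-Noise matrices in which the singular values of the noise are replaced by arbitrary weights.

## 1 Introduction

We deal with a random matrix $X_N$ with entries in $\mathbb F=\mathbb R$ or $\mathbb C$, of one of the following two kinds.

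- **(W)** $X_N$ is an $N\times N$ self-adjoint matrix.
- **(R)** $X_N$ is an $n\times N$ matrix, and $n/N\to c\in\,]0,1[$.

The laws of the entries may depend on their position and on $N$. For some constant $C_0$, we assume the following.

- The entries are centered, and independent up to the symmetry in (W). If $\mathbb F=\mathbb C$, real and imaginary parts are independent.
- The diagonal entries in (W) have a common variance in $[1/C_0,C_0]$. All other entries have variance $1$, shared equally between the real and imaginary parts if $\mathbb F=\mathbb C$.
- Every entry $x$ satisfies $\mathbb E\exp(|x|/C_0)\le2$.

In case (W), $U_N$ is the matrix of eigenvectors of $X_N$, ordered by increasing eigenvalue. In case (R), $U_N$ ($n\times n$) and $V_N$ ($N\times n$) are the matrices of left and right singular vectors, ordered likewise. Each eigenvector, or pair of singular vectors, is multiplied by an independent uniform sign or phase. We set $\mathbb G_m=SO(m)$ if $\mathbb F=\mathbb R$ and $\mathbb G_m=U(m)$ if $\mathbb F=\mathbb C$.

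For the Information-Plus-Noise model $(A_N+\sigma X_N/\sqrt N)(A_N+\sigma X_N/\sqrt N)^*$, Capitaine [Ca] computed the limiting projection of the eigenvectors of the outliers onto those of the spikes. Her proof replaces $X_N$ by a Gaussian matrix, whose singular vectors are Haar distributed. This raises the question whether the singular vectors of $X_N$ themselves act as Haar matrices on deterministic matrices, up to and including the outliers.

The problem of showing that eigenvector matrices are "asymptotically Haar" goes back to Silverstein [Si]. Three types of results are known.

- Partial sums over consecutive eigenvectors were studied in [Si, BG, BPZ].
- Finitely many eigenvector projections are asymptotically Gaussian [KY, TV1, BY, MY], and matrix elements of deterministic observables have the Haar order of magnitude [CES]. For smooth entries, Benigni and Lopatto [BL] recently reached up to $N^{1/2-\varepsilon}$ projections.
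- Norms of polynomials in $X_N$ and deterministic matrices converge [HT, Ma, An, BC, BvH]. These theorems cover continuous functions of $X_N$, which do not distinguish neighbouring eigenvectors.

For a Haar unitary matrix, strong asymptotic freeness from deterministic matrices is due to Collins and Male [CM]. For traces, a form of freeness which extends to approximate commutants is proved in [JK]. Our results concern all the eigenvectors at once, each one individually labelled, at the level of the operator norm.

**Theorem 1.1.** *Consider case (W), and let $O_N$ be an independent Haar matrix of $\mathbb G_N$. Let $\mathbf A_N$ be a fixed number of deterministic matrices with uniformly bounded norms, and let $x_N,y_N$ be deterministic unit vectors. For every $*$-polynomial $P$, the following convergences hold in probability.*

*(i)* $\big(\|P(U_N,\mathbf A_N)\|-\|P(O_N,\mathbf A_N)\|\big)_+\to0$.

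*(ii)* $\langle x_N,P(U_N,\mathbf A_N)y_N\rangle-\mathbb E\langle x_N,P(O_N,\mathbf A_N)y_N\rangle\to0$, *and likewise for the normalized trace.*

**Theorem 1.2.** *Consider case (R). Let $O_n$ be a Haar matrix of $\mathbb G_n$, and let $O'$ consist of the first $n$ columns of a Haar matrix of $\mathbb G_N$, with $X_N,O_n,O'$ independent. Then (i) and (ii) hold with $U_N$ and $O_N$ replaced by the square matrices of size $n+N$*
$$\begin{pmatrix}U_N&0\\V_N&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}O_n&0\\O'&0\end{pmatrix}.$$

The family $\mathbf A_N$ is not required to converge, and it may have spikes. Recall that a family *converges strongly* if the normalized traces and the norms of its $*$-polynomials converge to those of a family in a $C^*$-algebra with a faithful trace.

**Corollary 1.3.** *In case (W), if $(O_N,\mathbf A_N)$ converges strongly in probability, then so does $(U_N,\mathbf A_N)$, to the same limit. In particular, if $\mathbb F=\mathbb C$ and $\mathbf A_N$ converges strongly to $\mathbf a$, then*
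$$\|P(U_N,\mathbf A_N)\|\to\|P(u,\mathbf a)\|\quad\text{in probability},$$
*where $u$ is a Haar unitary free from $\mathbf a$.*

**Corollary 1.4.** *In case (R), let $A_N$ ($n\times N$) and $B_N$ ($n\times n$) be deterministic and uniformly bounded. Set*
$$M_N=(A_N+U_NB_NV_N^*)(A_N+U_NB_NV_N^*)^*,$$
*and define $M_N^\circ$ in the same way with $O_n,O'$. For every $\varepsilon>0$,*
$$\mathbb P\big(\mathrm{spect}(M_N)\subset\mathrm{spect}(M_N^\circ)+[-\varepsilon,\varepsilon]\big)\to1 .$$
*Moreover, for continuous $h$ and deterministic $\Gamma_N$ of bounded rank and norm,*
$$\operatorname{Tr}[h(M_N)\Gamma_N]-\mathbb E\operatorname{Tr}[h(M_N^\circ)\Gamma_N]\to0\quad\text{in probability}.$$

If $B_N$ is diagonal and lists the typical singular values of $\sigma X_N/\sqrt N$ in increasing order, then $M_N$ is the model of [Ca] up to $o(1)$ in norm. The last convergence is then the comparison on which her eigenvector formula rests. Corollary 1.4 allows one to delete, reweight, permute or mix the modes of the noise in any deterministic way.

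**Remark 1.5.** Polynomials cannot be replaced by all functions which are Lipschitz for the operator norm. Take entries $\pm1$ in (W), and let $\gamma$ be the diagonal matrix of semicircle quantiles. The distance from $U\gamma U^*$ to the set of matrices with entries $\pm N^{-1/2}$ tends to $0$ for $U=U_N$, and stays bounded below for $U=O_N$.

Our convergences are in probability, and our tail assumption is stronger than that of [Ca]. We do not treat $c=1$ in (R), nor the full eigenbasis of the deformed matrix itself.

Section 2 reduces the problem to four propositions, which are proved in Sections 3 to 6. Section 7 completes the proofs. Appendix A contains a comparison lemma, and Appendix B states the known estimates that we use.

## 2 Sketch of the proof

We treat both cases together. In (W), put $d=n=N$, $W=X_N/\sqrt N$ and $T^\circ=O_N$. In (R), put
$$d=n+N,\qquad W=\frac1{\sqrt N}\begin{pmatrix}0&X_N\\X_N^*&0\end{pmatrix},\qquad T^\circ=\frac1{\sqrt2}\begin{pmatrix}O_n\\O'\end{pmatrix}.$$
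Let $\mathfrak p$ be the real vector space of matrices having the form of $W$. A random element of $\mathfrak p$ is *admissible* if it satisfies our assumptions, possibly with a larger $C_0$.

For $M\in\mathfrak p$, let $\lambda_1(M)\le\dots\le\lambda_n(M)$ be its $n$ largest eigenvalues and $\Lambda(M)$ their diagonal matrix. Let $T(M)$ be the $d\times n$ matrix of corresponding eigenvectors, with random phases. Thus $T(W)$ is $U_N$ in (W) and $2^{-1/2}\binom{U_N}{V_N}$ in (R).

Let $G\in\mathfrak p$ have density proportional to $\exp(-\nu N\operatorname{Tr}G^2)$, with $\nu=1/4$ in the real case and $\nu=1/2$ in the complex case. Then $T(G)$ is independent of $\Lambda(G)$. Its law, which we call *uniform*, is invariant under right multiplication by $\mathbb G_n$. We choose real coordinates
$$W=N^{-1/2}\sum_\alpha\xi_\alpha E_\alpha,\qquad G=N^{-1/2}\sum_\alpha g_\alpha E_\alpha,$$
where the $g_\alpha$ are standard Gaussian variables and $E_\alpha$ is supported by two positions $(p,p'),(p',p)$. The $\xi_\alpha$ are independent, with variance $1$ unless $p=p'$.

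Let $\gamma_i$ be the classical location of $\lambda_i(W)$. "W.o.p." means with probability at least $1-N^{-D}$, for every $D$ and large $N$. The constants $C,c_1>0$ do not depend on $N$ and may change from line to line. We fix
$$\eta=N^{-1/500},\qquad t=\eta^{1/2},\qquad\tau=\eta^{16},\qquad\beta=\eta^{-17},\qquad\delta=10^{-5},\qquad r=N^{-1-\delta}.$$
Let $\Omega(M)$ be the event $\max_i|\lambda_i(M)-\gamma_i|\le\eta^2$. Fix $f_0\in C_c^\infty(\mathbb R)$, with values in $[0,1]$, equal to $1$ near the limiting support of the $\gamma_i$, and vanishing on $]-\infty,0]$ in case (R). On $\Omega(M)$ we have $f_0(M)=T(M)T(M)^*$.

Let $\iota$ be the $d\times n$ matrix of the first $n$ coordinate vectors. Fix $k$. Let $a,b\in M_k(\mathbb C)$ and $A\in M_k(\mathbb C)\otimes M_d(\mathbb C)$ be deterministic contractions, with $b$ and $A$ Hermitian. Set
$$L(T)=A+b\otimes TT^*+a\otimes T\iota^*+a^*\otimes\iota T^*,\qquad z_N=\mathbb E\,\lambda_{\max}(L(T^\circ)).$$
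By linearization, the theorems follow from the next statement.

**Proposition 2.1.** *For every $\varepsilon\in\,]0,1[$, $\ \mathbb P\big(\lambda_{\max}(L(T(W)))\ge z_N+3\varepsilon\big)\to0$.*

The main obstacle is that $T(W)$ is a singular function of the entries wherever two eigenvalues nearly collide. As noted in [BL], level repulsion does not allow a union bound over many eigenvalues. We shall instead discard the offending columns by an operator inequality.

**Step A: a majorant.** For a positive definite $\omega\in M_k(\mathbb C)$ and a diagonal $n\times n$ matrix $0\le D\le1$, put
$$\Delta=\omega^{1/2}\otimes T-a^*\omega^{-1/2}\otimes\iota,$$
$$L_\omega(\Pi,T,D)=A+(b+\omega)\otimes\Pi+a^*\omega^{-1}a\otimes\iota\iota^*-\Delta(1\otimes D)\Delta^* .$$
Completing the square in this way is inspired by Lehner's formula [Le]. We have $L_\omega(TT^*,T,1)=L(T)$. Moreover, $L_\omega$ is decreasing in $D$ and does not depend on the columns $i$ of $T$ with $D_{ii}=0$. Write $P_S$ for the coordinate projection associated with $S\subset\{1,\dots,n\}$.

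**Proposition 2.2.** *There exist $\kappa_0\in\,]0,1/2]$, $c_0>0$ and, for large $N$, a matrix $c_0\le\omega\le9$ such that, for every $S$ with $|S|\le\kappa_0n$,*
$$\mathbb P\big(\lambda_{\max}(L_\omega(T^\circ T^{\circ*},T^\circ,1-P_S))>z_N+\varepsilon\big)\le e^{-c_0N}.$$

Fix this $\omega$. Put $\kappa=\kappa_0/6$ and $\ell=\lfloor\eta n\rfloor$. Let $I_1,\dots,I_m$ be consecutive intervals of $\ell$ integers which cover $[\kappa n,(1-\kappa)n]$ up to at most $\ell$ indices. Choose $J_w\subset I_w$ with $|J_w|=\lfloor(1-2\kappa)\ell\rfloor$, and set $J=\bigcup_wJ_w$. Then $|J^c|\le5\kappa n$ for large $N$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $]-\infty,1.1]$ and to $0$ on $[1.3,\infty[$. Denoting by $\mu_1,\dots,\mu_d$ all the eigenvalues of $M$, define
$$q_i(M)=\sum_{j=1}^d\frac{r^2}{(\lambda_i(M)-\mu_j)^2+r^2},\qquad D(M)=\operatorname{diag}\big(\mathbf 1_{i\in J}\,\chi(q_i(M))\big),$$
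and $S(M)=\{i:D(M)_{ii}<1\}$. These depend on $\Lambda(M)$ only, and $S(M)\supset J^c$.

Let $\psi:\mathbb R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $]-\infty,2\varepsilon]$ and to $1$ on $[3\varepsilon,\infty[$. Set
$$F(\Pi,T,D)=\psi\Big(N^{-\delta}\log\operatorname{Tr}e^{N^\delta L_\omega(\Pi,T,D)}-z_N\Big).$$
On contractions, $F$ is $C$-Lipschitz for the operator norm. By monotonicity in $D$ and (B1), the probability in Proposition 2.1 is at most
$$\mathbb E\,F(f_0(W),T(W),D(W))+o(1).\tag{2.1}$$

**Step B: adding a Gaussian component.** We use a four moment argument with a gap cutoff, as in [TV1, TV2], and the approximate moment matching of [EYY].

**Proposition 2.3.** *There is an admissible $W_0$, independent of $G$, such that $H=\sqrt{1-t}\,W_0+\sqrt t\,G$ satisfies*
$$\mathbb E\,F(f_0(W),T(W),D(W))-\mathbb E\,F(f_0(H),T(H),D(H))\to0 .$$
*Moreover $\mathbb P(|S(H)|>\kappa_0n)\to0$.*

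**Step C: replacing the eigenvectors by a smooth frame.** In the bulk, $\gamma_{i+1}-\gamma_i$ is of order $1/N$. We can therefore choose smooth functions $0\le f_w\le1$, $w=1,\dots,m$, with disjoint supports of length $O(\eta)$ inside the bulk and $h$-th derivatives $O(\eta^{-h})$, having the following property. On $\Omega(M)$, $f_w(\lambda_i)=0$ for $i\notin I_w$, and $f_w(\lambda_i)=1$ for at least $(1-\kappa)\ell$ indices.

Let $\Gamma$ be an independent $d\times n$ matrix with i.i.d. $\mathbb F$-Gaussian entries of variance $1/\ell$. Let $g\in C_c^\infty(]0,\infty[)$ satisfy $0\le g(x)\le x^{-1/2}$, with equality $g(x)=x^{-1/2}$ on $[\kappa^2/16,9]$. Define
$$Z(M)=\sum_{w=1}^mf_w(M)\,\Gamma P_{J_w},\qquad\Theta(M)=Z(M)\,g\big(Z(M)^*Z(M)\big).$$
The matrix $\Theta(M)$ is a contraction.

**Proposition 2.4.** $\ \mathbb E\,F(f_0(H),T(H),D(H))-\mathbb E\,F(f_0(H),\Theta(H),D(H))\to0$.

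**Step D: comparison with the Gaussian case.** The frame $\Theta(H)$ varies only at the scale $\eta$. An entropy bound separates it from the microscopic quantity $D(H)$.

**Proposition 2.5.** $\ \mathbb E\,F(f_0(H),\Theta(H),D(H))\to0$.

Proposition 2.1 follows from (2.1) and Propositions 2.3 to 2.5.

## 3 Proof of Proposition 2.2

In this section $T$ stands for $T^\circ$. Put $z=z_N+\varepsilon/2$ and $\epsilon_1=\varepsilon/64$. We first find a matrix $\omega_S$ for each set $S$ of even cardinality with $4\le|S|\le\kappa_1n$, where $\kappa_1$ is a small constant.

Define
$$L^S=A+b\otimes TT^*+a\otimes T(1-P_S)\iota^*+a^*\otimes\iota(1-P_S)T^*=\tfrac12\big[L(T)+L(T(1-2P_S))\big].$$
Since $1-2P_S\in\mathbb G_n$, both terms in the bracket have the same law. By (B4), outside probability $Ce^{-c_1N}$,
$$L(T)\le z_N+\varepsilon/4\qquad\text{and}\qquad L^S\le z_N+\varepsilon/4.\tag{3.1}$$

Let $T_S$ and $\iota_S$ consist of the columns indexed by $S$. Put
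$$Y=(1_k\otimes T_S,\ 1_k\otimes\iota_S),\qquad\varphi(x)=\frac1{\max(z-x,\varepsilon/4)},\qquad\mathcal M=Y^*\varphi(L^S)Y .$$
We have $YY^*\le2$. Also $1/9\le\varphi(L^S)\le4/\varepsilon$, because $\|L^S\|\le4$.

The matrix $L^S$ is unchanged when $T$ is multiplied on the right by an element of $\mathbb G_{|S|}$ acting on the coordinates in $S$. This group contains $-1$ and acts irreducibly on $\mathbb C^S$. Hence
$$\mathbb E\mathcal M=\begin{pmatrix}\mathfrak g\otimes1&0\\0&\mathcal M_2\end{pmatrix},\qquad\mathfrak g\in M_k(\mathbb C),\qquad\frac19\le\mathfrak g,\ \mathcal M_2\le\frac4\varepsilon .$$
For unit vectors $x,y$, the function $\langle x,\mathcal My\rangle$ is $C$-Lipschitz in $T$ for the Hilbert–Schmidt norm. Apply (B4) on a net of the unit sphere of cardinality $e^{Ck|S|}$. If $\kappa_1$ is small enough, depending only on $k,\varepsilon,c$, then outside probability $Ce^{-c_1N}$ the matrix $\mathcal M$ is invertible and
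$$\|\mathcal M^{-1}-(\mathbb E\mathcal M)^{-1}\|\le\epsilon_1.\tag{3.2}$$

On the event (3.1)–(3.2), $\mathcal M=Y^*(z-L^S)^{-1}Y$. Therefore, for Hermitian $K$,
$$L^S+YKY^*<z\quad\Longleftrightarrow\quad K<\mathcal M^{-1}.\tag{3.3}$$
Indeed, $(z-L^S)^{-1/2}YKY^*(z-L^S)^{-1/2}$ and $\mathcal M^{1/2}K\mathcal M^{1/2}$ have the same nonzero eigenvalues.

Now $L(T)=L^S+YK_0Y^*$ with $K_0=\begin{pmatrix}0&a\otimes1\\a^*\otimes1&0\end{pmatrix}$, and $L(T)+4\epsilon_1YY^*<z$. By (3.2) and (3.3), we obtain the deterministic inequality
$$(\mathbb E\mathcal M)^{-1}-2\epsilon_1-K_0>\epsilon_1.$$
Set $\omega_S=\mathfrak g^{-1}-2\epsilon_1$. The upper left block shows that $\epsilon_1\le\omega_S\le9$. Taking the Schur complement gives $\mathcal M_2^{-1}-2\epsilon_1>a^*\omega_S^{-1}a\otimes1$. Thus
$$K_1:=\operatorname{diag}(\omega_S\otimes1,\ a^*\omega_S^{-1}a\otimes1)\le(\mathbb E\mathcal M)^{-1}-2\epsilon_1<\mathcal M^{-1}.$$
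By (3.3) again, outside probability $Ce^{-c_1N}$,
$$L_{\omega_S}(TT^*,T,1-P_S)=L^S+YK_1Y^*<z_N+\varepsilon/2.\tag{3.4}$$

It remains to remove the dependence on $S$. Choose a net $\omega_1,\dots,\omega_{n_0}$ of $\{\epsilon_1\le\omega\le9\}$, independent of $N$, such that replacing $\omega$ by the nearest $\omega_j$ changes $L_\omega$ by at most $\varepsilon/2$. Put $\kappa_0=\kappa_1/(2n_0)$ and $c_0=\min(\epsilon_1,c_1/2)$.

Suppose that each $\omega_j$ violates the conclusion for some set $S_j$. Choose $S\supset\bigcup_jS_j$ of even cardinality between $4$ and $\kappa_1n$, and let $\omega_j$ be nearest to $\omega_S$. Since $1-P_{S_j}\ge1-P_S$, (3.4) contradicts the choice of $S_j$. $\square$

## 4 Proof of Proposition 2.3

Fix a compact interval $\mathcal B$ in the interior of the limiting support, and $c_2>0$, such that every $\gamma_i$ with $i\in J$ is at distance at least $2c_2$ from $\mathcal B^c$. Call $M\in\mathfrak p$ *regular* if $|\lambda_i(M)-\gamma_i|\le c_2$ for $i\in J$, and
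$$\big|(x+\mathrm i/N-M)^{-1}_{pp'}\big|\le N^\delta\qquad\text{for all }x\in\mathcal B\text{ and all }p,p'.$$
Take imaginary parts of the diagonal entries. For a regular $M$, eigenvectors with eigenvalue in $\mathcal B$ have squared coordinates at most $N^{\delta-1}$. Each subinterval of $\mathcal B$ of length $1/N$ contains at most $CN^\delta$ eigenvalues.

Let $\bar F(M)$ be the average of $F(f_0(M),T(M),D(M))$ over the phases. It depends on $M$ only, because $D_{ii}=0$ when $\lambda_i$ is multiple.

**Lemma 4.1.** *If $M$ is regular, then $\theta\mapsto\bar F(M+\theta E_\alpha)$ is smooth near $0$. For $h\le5$, its $h$-th derivative at $0$ is bounded by $CN^{7\delta h}$.*

*Proof.* Let $(\mu_j,v_j)_{j\le d}$ be the eigenpairs of $M$, numbered so that $\mu_i=\lambda_i$ for $i\le n$. Let $(p,p')$ be the position of $E_\alpha$, and put
$$w_j=|v_j(p)|+|v_j(p')|+N^{-1/2}.$$
Then $\sum_jw_j^2\le C$, and $w_j^2\le CN^{\delta-1}$ if $\mu_j\in\mathcal B$. Summing over intervals of length $1/N$ gives, for every $z\in\mathbb C$,
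$$\sum_{j:\ \mu_j\in\mathcal B,\ |z-\mu_j|\ge r/2}\frac{w_j^2}{|z-\mu_j|}\le CN^{3\delta}.\tag{4.1}$$
If $|z-\lambda_i|\le2r$ for some $i\in J$, the restriction $\mu_j\in\mathcal B$ can be dropped.

Call $i\in J$ *active* if $q_i(M)<3/2$. For the other indices, $D(M+\theta E_\alpha)_{ii}=0$ near $\theta=0$, by continuity. If $i$ is active, then $|\lambda_i-\mu_j|>r$ for all $j\ne i$.

Let $\hat E$ be the matrix of $E_\alpha$ in the basis $(v_j)$, so that $|\hat E_{jl}|\le Cw_jw_l$. Take a complex $\theta$ with $|\theta|\le N^{-4\delta}$. For active $i$, we look for an eigenvalue $\lambda_i+s$ with eigenvector $e_i+y$, where $y_i=0$. The equations are
$$s=\theta\,(\hat E(e_i+y))_i,\qquad y_j=\frac{\theta\,(\hat E(e_i+y))_j}{\lambda_i+s-\mu_j}\quad(j\ne i).$$
Consider the set $|s|\le r/4$, $\sum_jw_j|y_j|\le w_i$, with the norm $|s|/r+\sum_jw_j|y_j|/w_i$. By (4.1), the right-hand sides map this set into itself, with Lipschitz constant $CN^{-\delta}$. The fixed point $(s_i(\theta),y^{(i)}(\theta))$ is therefore analytic in $\theta$, and
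$$|y^{(i)}_j|\le CN^{-4\delta}\frac{w_iw_j}{|\lambda_i-\mu_j|}.$$
By Schur's test with the weights $w_j$ and (4.1), the matrix with columns $y^{(i)}$, $i$ active, has norm at most $CN^{-\delta}$.

Multiply $e_i+y^{(i)}$ by the analytic factor $\big(1+\sum_jy^{(i)}_j(\theta)\overline{y^{(i)}_j(\bar\theta)}\big)^{-1/2}$. We obtain an analytic matrix $T(\theta)$ of norm at most $C$. For real $\theta$ near $0$, its columns are the active columns of $T(M+\theta E_\alpha)$, up to phases.

Next, put $\mathcal R_\theta(z)=(z-M-\theta E_\alpha)^{-1}$ and $z_\pm=\lambda_i+s_i(\theta)\pm\mathrm ir$. For real $\theta$ near $0$,
$$q_i(M+\theta E_\alpha)=\frac{\mathrm ir}2\big[\operatorname{Tr}\mathcal R_\theta(z_+)-\operatorname{Tr}\mathcal R_\theta(z_-)\big].$$
By (4.1), the entries of $\mathcal R_0(z_\pm)$ and $r\mathcal R_0(z_\pm)^2$ with indices in $\{p,p'\}$ are $O(N^{3\delta})$. Also $r|\operatorname{Tr}\mathcal R_0(z_\pm)|\le CN^{2\delta}$, since $w_j^2\ge1/N$. The Neumann series then shows that the right-hand side is analytic and $O(N^{2\delta})$ on the disc $|\theta|\le N^{-4\delta}$.

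By Cauchy's inequalities, the $h$-th derivatives at $0$ of $T(\theta)$ and $D(M+\theta E_\alpha)$ have norm at most $CN^{6\delta h}$. Those of $f_0(M+\theta E_\alpha)$ are bounded. Hence the $h$-th derivative of $L_\omega$ is $O(N^{6\delta h})$, for any choice of phases. Duhamel's formula and Hölder's inequality bound the $h$-th derivative of $\operatorname{Tr}e^{N^\delta L_\omega}$ by $CN^{7\delta h}\operatorname{Tr}e^{N^\delta L_\omega}$. The lemma follows. $\square$

We now construct $W_0$. Let $m_3,m_4$ be the moments of an off-diagonal $\xi_\alpha$, and put $m_3'=m_3(1-t)^{-3/2}$. Let $x_-<0<x_+$ be the roots of $x^2-m_3'x-(m_4-m_3^2)$.

Since $m_4-m_3^2\ge1$, there is a probability measure on $\{x_-,0,x_+\}$ giving mass $1/(|x_\pm|(x_+-x_-))$ to $x_\pm$. Its first four moments are $0$, $1$, $m_3'$ and $m_4+O(t)$. We take it as the law of the coordinate $\alpha$ of $W_0$. The corresponding coordinates of $W$ and $H$ then have the same first three moments, and their fourth moments differ by $O(t)$. On the diagonal, we take Gaussian entries for $W_0$, with the variance which makes those of $W$ and $H$ agree.

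Replace the coordinates of $W$ by those of $H$ one at a time. Let $M^\alpha$ be the current hybrid matrix with coordinate $\alpha$ set to zero. The hybrid matrices are admissible. By (B1), (B2) with exponent $\delta/2$, and a resolvent expansion, w.o.p. $M^\alpha+\theta E_\alpha$ is regular for all real $|\theta|\le N^{-1/4}$. This event depends on $M^\alpha$ only.

On this event, apply Taylor's formula and Lemma 4.1. Outside it, or when the new or old coordinate exceeds $N^{1/4}$ in modulus, the contribution is negligible, since $0\le\bar F\le1$. The total error is at most
$$CN^2\big(tN^{-2+28\delta}+N^{-5/2+35\delta}\big)+CN\cdot N^{-3/2+21\delta}+o(1)\to0 .$$

Finally, suppose that $H$ is regular and that $i\in J$ has both neighbouring gaps larger than $N^{-1-\delta/4}$. The bound on the number of eigenvalues gives $q_i\le1+CN^{-\delta/2}$, so $i\notin S(H)$. By (B3), $|S(H)|\le5\kappa n+o(N)$ in probability. $\square$

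## 5 Proof of Proposition 2.4

Write $T=T(H)$, $\Lambda=\Lambda(H)$ and $H_0=\sqrt{1-t}\,W_0$. Define the admissible matrix
$$G^\flat=\sqrt{1-t}\,G-\sqrt t\,W_0,\qquad\text{so that}\qquad G=\sqrt t\,H+\sqrt{1-t}\,G^\flat.$$

### 5.1 Compression to a spectral window

The next lemma is an operator norm relative of the equipartition principle of [BES].

**Lemma 5.1.** *W.o.p., $\max_w\|P_{I_w}T^*G^\flat TP_{I_w}\|\le C\sqrt\eta$.*

*Proof.* Let $\tilde f$ be a smooth bump at scale $\eta$, equal to $1$ on the $\eta^2$-neighbourhood of the interval spanned by $\{\gamma_i:i\in I_w\}$. Let $\phi\in C_c^\infty(\mathbb R)$ satisfy $\phi(x)=x$ on $[-3,3]$. Given $G$, the matrix
$$Q=\pm\tilde f(H)\,\phi(G^\flat)\,\tilde f(H)$$
is a bounded $C\eta^{-1}$-tame function of $W_0$, in the sense of Appendix A.

If $W_0$ is replaced by an independent copy of $G$, then $H$ and $G^\flat$ become independent copies of $G$. In that case, outside probability $Ce^{-N^{1/3}}$, the rank of $\tilde f(H)$ is $O(\eta N)$ and $\|G^\flat\|\le3$, by (B5). A net argument on the range of $\tilde f(H)$ then gives $\|Q\|\le C\sqrt\eta$, outside probability $e^{-\eta N}$.

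By Lemma A.1, the original matrix satisfies $\mathbb E\operatorname{Tr}e^{\beta Q}\le4d\,e^{C\beta\sqrt\eta}$. Markov's inequality yields $\|Q\|\le(C+1)\sqrt\eta$ w.o.p. We conclude by (B1), applied to $H$ and $G^\flat$. $\square$

### 5.2 Invariance under rotations of the windows

Let $\mathcal K\subset\mathbb G_n$ be the product over $w$ of the groups $SO(\ell)$, or $SU(\ell)$, acting on the coordinates in $I_w$. Let $R$ be an independent Haar element of $\mathcal K$. That a Gaussian component mixes neighbouring eigenvectors is the principle behind [BY]. Here we obtain this mixing in operator norm, by integration by parts on $\mathcal K$.

**Lemma 5.2.** *Let $\mathcal F(T,\Lambda)$ be bounded, smooth in $T$, and such that $|\mathcal F(TR_1,\Lambda)-\mathcal F(TR_2,\Lambda)|\le\|R_1-R_2\|$ for $R_1,R_2\in\mathcal K$. Then*
$$|\mathbb E\,\mathcal F(T,\Lambda)-\mathbb E\,\mathcal F(TR,\Lambda)|\le C\sqrt t\,\log^2N .$$

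*Proof.* Given $W_0$, the density of $H$ with respect to the law of $\sqrt t\,G$ is proportional to $\exp(2\nu Nt^{-1}\operatorname{Tr}H_0H)$. Hence, given $(W_0,\Lambda)$, the density of $T$ with respect to the uniform law is
$$\rho(T)\propto\exp\big(\nu'Nt^{-1}\operatorname{Tr}(T^*H_0T\Lambda)\big),$$
where $\nu'=2\nu$ in (W) and $\nu'=4\nu$ in (R).

For $\zeta$ in the Lie algebra of $\mathcal K$, let $\partial_\zeta$ be the derivative along $Te^{s\zeta}$ at $s=0$. Put $\mathcal L=\ell^{-1}\sum_\zeta\partial_\zeta^2$, the sum being over a Hilbert–Schmidt orthonormal basis. Let $\mathcal F_s=e^{s\mathcal L}\mathcal F$. It is an average of right translates of $\mathcal F$, so it has the same Lipschitz property. Integration by parts gives
$$\frac d{ds}\mathbb E\,\mathcal F_s=-\frac1\ell\,\mathbb E\,\partial_\Xi\mathcal F_s,\qquad\Xi=\sum_\zeta(\partial_\zeta\log\rho)\,\zeta=-\frac{\nu'N}t\sum_wP_{I_w}[\Lambda,T^*H_0T]P_{I_w}.$$
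Moreover $|\partial_\Xi\mathcal F_s|\le\|\Xi\|$.

We have
$$T^*H_0T=(1-t)\Lambda-\sqrt{t(1-t)}\;T^*G^\flat T.$$
On $\Omega(H)$, the eigenvalues indexed by $I_w$ lie in an interval of length $C\eta$. Lemma 5.1 therefore gives $\|\Xi\|\le CNt^{-1/2}\eta^{3/2}$ w.o.p. In all cases $\|\Xi\|\le CNt^{-1/2}\|H\|\|G^\flat\|$. Consequently
$$\Big|\frac d{ds}\mathbb E\,\mathcal F_s\Big|\le C\sqrt{\eta/t}=C\sqrt t .$$

For the Hilbert–Schmidt metric, $\mathcal K$ has Ricci curvature at least $(\ell-2)/4$ and diameter at most $2\pi\sqrt N$. The function $R\mapsto\mathcal F(TR,\Lambda)$ is $1$-Lipschitz for this metric. By the Bakry–Émery gradient bound [BGL], $R\mapsto\mathcal F_s(TR,\Lambda)$ is $e^{-s/5}$-Lipschitz. These two functions have the same Haar average, so
$$\Big|\mathcal F_s(T,\Lambda)-\int\mathcal F(TR,\Lambda)\,dR\Big|\le2\pi\sqrt N\,e^{-s/5}.$$
Take $s=\log^2N$. $\square$

### 5.3 The smooth frame

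For $M\in\mathfrak p$ we have $f_w(M)=T(M)f_w(\Lambda(M))T(M)^*$. Therefore
$$\Theta(M)=T(M)\hat\Theta,\tag{5.1}$$
where $\hat\Theta$ is defined like $\Theta$, from $\Lambda(M)$ and the $n\times n$ matrix $T(M)^*\Gamma$. The latter is Gaussian and independent of $(M,T(M))$.

On $\Omega(M)$, the matrix $f_w(\Lambda)T^*\Gamma P_{J_w}$ has its rows in $I_w$. It contains a Gaussian block with at least $(1-\kappa)\ell$ rows and $|J_w|$ columns. By (B5), its $|J_w|$ singular values lie in $[\kappa/4,3]$ for every $w$, outside conditional probability $e^{-N^{1/3}}$. Then $\hat\Theta$ maps $\mathbb F^{J_w}$ isometrically into $\mathbb F^{I_w}$ and vanishes on the coordinates outside $J$. Since $|J_w|<\ell$, it follows that
$$\hat\Theta=R'P_J\qquad\text{for some }R'\in\mathcal K,\tag{5.2}$$
and $R'$ can be chosen as a measurable function of $\hat\Theta$.

Recall that $D=D(H)$ is a function of $\Lambda$. Set
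$$\mathcal F^{(1)}(T,\Lambda)=F(TT^*,T,D),\qquad\mathcal F^{(2)}(T,\Lambda)=\mathbb E_{\hat\Theta}\,F(TT^*,T\hat\Theta,D).$$
The two expectations in Proposition 2.4 equal $\mathbb E\mathcal F^{(1)}+o(1)$ and $\mathbb E\mathcal F^{(2)}+o(1)$. By Lemma 5.2, we may replace $T$ by $TR$ in both. On the event (5.2), $R\hat\Theta$ has the same conditional law as $RP_J$. Finally $F(TT^*,TRP_J,D)=F(TT^*,TR,D)$, because $D$ is supported in $J$. The two expectations thus differ by $o(1)$. $\square$

## 6 Proof of Proposition 2.5

Put $Q_D(M)=L_\omega(f_0(M),\Theta(M),D)$. This matrix always has norm at most $C$. Let $\mathcal E$ be the event $\|\Gamma\|\le2(\sqrt d+\sqrt n)/\sqrt\ell$, whose probability tends to $1$.

On $\mathcal E$, $Z$ is a sum of at most $\eta^{-1}$ terms, and $\|\Gamma\|\le C\eta^{-1/2}$. By the rules of Appendix A, the masses of the $h$-th derivatives of $Z$, $Z^*Z$, $g(Z^*Z)$ and $\Theta$ are respectively
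$$O(\eta^{-h-3/2}),\qquad O(\eta^{-4h}),\qquad O(\eta^{-4h}),\qquad O(\eta^{-6h}).$$
Hence, for large $N$, $Q_D$ is $\eta^{-7}$-tame for every $D$. Note that $\beta\eta^{-7}\le N^{1/20}$.

Split the Gaussian component as
$$H=H_1+\sqrt\tau\,G_2,\qquad H_1=\sqrt{1-t}\,W_0+\sqrt{t-\tau}\,G_1,$$
with $G_1,G_2$ independent copies of $G$. The matrix $H_1/\sqrt{1-\tau}$ is admissible. On $\mathcal E\cap\{\|G_2\|\le3\}$, for every $D$,
$$\|Q_D(H)-Q_D(H_1)\|\le3\eta^{-7}\sqrt\tau=3\eta.\tag{6.1}$$
For a set $S\supset J^c$, define
$$\Psi(H_1,\Gamma,S)=\mathbf 1_{\mathcal E}\,\mathbf 1_{|S|\le\kappa_0n}\,\big(\lambda_{\max}(Q_{1-P_S}(H_1))-z_N-\varepsilon\big)_+ .$$

**Lemma 6.1.** *For every deterministic $S\supset J^c$, $\ \mathbb E\,e^{\beta\Psi(H_1,\Gamma,S)}\le5kd$.*

*Proof.* We may assume $|S|\le\kappa_0n$. Consider first $M=\sqrt{1-\tau}\,G$. By (B5), (5.1) and (5.2), outside probability $Ce^{-N^{1/3}}$,
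$$(f_0(M),\Theta(M))=(TT^*,TR'P_J),$$
where $T=T(M)$ is uniform and independent of $R'$. (Set $R'=1$ on the exceptional event.) The right-hand side has the law of $(T^\circ T^{\circ*},T^\circ P_J)$. In the real case, the restriction on determinants in $T^\circ$ is immaterial, since one can change the sign of a column outside $J$.

As $S\supset J^c$, Proposition 2.2 shows that $\lambda_{\max}(Q_{1-P_S}(M))\le z_N+\varepsilon$ outside probability $Ce^{-N^{1/3}}$. Therefore
$$\mathbb E\operatorname{Tr}e^{\beta(Q_{1-P_S}(M)-z_N-\varepsilon)}\le kd\,\big(1+Ce^{C\beta-N^{1/3}}\big)\le2kd .$$
Apply Lemma A.1 conditionally on $\Gamma\in\mathcal E$, and use $e^{x_+}\le1+e^x$. $\square$

The set $S=S(H)$ is random, but it carries little information about $H_1$. Let $\bar H\in\mathfrak p$ be deterministic, with $\lambda_i(\bar H)=\sqrt{1-\tau}\,\gamma_i$. Let $\pi$ be the law of $S(\bar H+\sqrt\tau\,G)$.

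By invariance of $G_2$, the conditional law of $S(H)$ given $H_1$ is unchanged if we rotate $H_1$ so that it has the same eigenvectors as $\bar H$. Relative entropy decreases under measurable maps. The formula for a Gaussian shift and (B1) thus give
$$\mathbb E\,\mathrm{Ent}\big(\mathrm{Law}(S(H)\mid H_1)\,\big|\,\pi\big)\le\frac{2\nu N}\tau\,\mathbb E\sum_{i=1}^n\big(\lambda_i(H_1)-\sqrt{1-\tau}\,\gamma_i\big)^2\le\frac{N^\delta}\tau .$$
Now use the Donsker–Varadhan inequality, with reference measure $\mathrm{Law}(H_1,\Gamma)\otimes\pi$. Together with Lemma 6.1, it yields
$$\mathbb E\,\Psi(H_1,\Gamma,S(H))\le\frac{N^\delta/\tau+\log(5kd)}\beta\to0.\tag{6.2}$$

Suppose that $\mathcal E$ holds, $\|G_2\|\le3$ and $|S(H)|\le\kappa_0n$. These events have probability tending to $1$, by Proposition 2.3. If $F(f_0(H),\Theta(H),D(H))>0$, then
$$\lambda_{\max}(Q_{D(H)}(H))>z_N+2\varepsilon-N^{-\delta}\log(kd).$$
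By (6.1) and $D(H)\ge1-P_{S(H)}$, this forces $\Psi\ge\varepsilon/2$ for large $N$. The proposition follows from (6.2). $\square$

## 7 Proof of Theorems 1.1 and 1.2 and of their corollaries

**Norms.** We use Pisier's linearization argument [Pi]. The matrix
$$\mathcal U(T)=\begin{pmatrix}1-TT^*&T\iota^*\\\iota T^*&1-\iota\iota^*\end{pmatrix}$$
is a self-adjoint unitary. Every square contraction is the average of two unitaries. Hence every polynomial in $T\iota^*$ and $\mathbf A_N$ is a corner of a polynomial in $\mathcal U(T)$ and finitely many deterministic unitaries $\mathbf B_N$ of size $2d$. Up to scaling, every self-adjoint polynomial of degree one in these unitaries and their adjoints, with matrix coefficients, has the form $L(T)$.

By Proposition 2.1 and (B4), each such polynomial satisfies
$$\big(\lambda_{\max}(L(T(W)))-\lambda_{\max}(L(T^\circ))\big)_+\to0\quad\text{in probability}.$$
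Any subsequence has a further subsequence along which this holds almost surely for all rational coefficients, and hence for all coefficients.

Fix such an outcome and a free ultrafilter along this subsequence. In the norm ultraproduct of the matrix algebras, consider the linear map which fixes $1$, $\mathbf B$, $\mathbf B^*$ and sends $\mathcal U(T^\circ)$ to $\mathcal U(T(W))$. By the last display, it is well defined and completely positive. Arveson's theorem, applied in a faithful representation, extends it to the generated $C^*$-algebra.

The extension sends the unitary generators to unitaries. These generators therefore lie in its multiplicative domain, so it is a $*$-homomorphism and does not increase norms. As the ultrafilter and the initial subsequence were arbitrary, (i) follows.

**Matrix elements.** Let $P$ and $P^\circ$ be the values of the polynomial at $T(W)$ and $T^\circ$. Put $m_N=\mathbb E\langle x,P^\circ y\rangle$. Add $xx^*$, $yy^*$ and $m_Nxy^*$ to the deterministic family, and apply (i) to
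$$xx^*Pyy^*-m_Nxy^*.$$
The norm of this matrix is $|\langle x,Py\rangle-m_N|$, and its Haar analogue tends to $0$ by (B4). This proves the first part of (ii).

The sequences $x_N,y_N$ are arbitrary and $P$ is bounded. The convergence thus holds in $L^1$, uniformly over unit vectors. Averaging over a basis gives the statement on traces. $\square$

**Proof of Corollary 1.3.** The convergence of traces follows from (ii), and the upper bound on norms from (i). For the lower bound, use $\|P\|^{2h}\ge N^{-1}\operatorname{Tr}(P^*P)^h$ and the faithfulness of the limiting trace, and let $h\to\infty$. The last assertion then follows from [CM, Theorem 1.4], which is the same statement for a Haar unitary matrix. $\square$

**Proof of Corollary 1.4.** Every polynomial in $M_N$ is a corner of a polynomial covered by Theorem 1.2. By uniform approximation, (i) and (ii) apply to $h(M_N)$ for every continuous $h$. Writing $\Gamma_N$ as a sum of rank one matrices gives the second assertion.

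For the first, cover a fixed interval containing both spectra by finitely many intervals of length $\varepsilon/3$. Apply (i) to continuous functions equal to $1$ on one of these intervals and supported in its $\varepsilon/3$-neighbourhood. $\square$

## Appendix A

We compare exponential moments of smooth matrix functions. The method, a cumulant expansion combined with a trace inequality, follows Brailovskaya and van Handel [BvH].

A smooth matrix-valued map $Q$ on $\mathfrak p$ is *$K$-tame*, where $K\ge1$, if the following holds. For every $M$ and $1\le h\le5$, there is a measure $\mu$ of mass at most $K^h$ on tuples of contractions such that, for all $E\in\mathfrak p$,
$$\frac{d^h}{d\theta^h}Q(M+\theta E)\Big|_{\theta=0}=\int Y_0\tilde EY_1\cdots\tilde EY_h\,d\mu,\qquad\tilde E=1_k\otimes E .$$
Such a map is $K$-Lipschitz for the operator norm. Masses of sums and products are estimated by Leibniz's rule. If $Q$ is Hermitian and $K$-tame and $f\in C_c^\infty(\mathbb R)$, then Fourier inversion and Duhamel's formula bound the mass of the $h$-th derivative of $f(Q)$ by
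$$CK^h\int|\hat f(s)|(1+|s|)^h\,ds.$$
For a bump at scale $\eta$, the integral is $O(\eta^{-h})$.

**Lemma A.1.** *Let $W$ be admissible, and let $Q$ be a bounded $K$-tame map with Hermitian values of size $kd$. If $\beta\ge1$ and $\beta K\le N^{1/20}$, then, for $N$ large independently of $Q$,*
$$\mathbb E\operatorname{Tr}e^{\beta Q(W)}\le2\,\mathbb E\operatorname{Tr}e^{\beta Q(G)}.$$

*Proof.* Put $\Phi=\operatorname{Tr}e^{\beta Q}$, and let $\partial_\alpha$ be the derivative in the direction $E_\alpha$. By Duhamel's formula, $\partial_\alpha^h\Phi$ is an integral, of total mass at most $C(\beta K)^h$, of terms
$$\operatorname{Tr}(Z_1\tilde E_\alpha Z_2\tilde E_\alpha\cdots Z_h\tilde E_\alpha).$$
Neither the measure nor the $Z_j$ depend on $\alpha$. Each $Z_j$ is a contraction or has the form $Ye^{s_j\beta Q}Y'$ with $Y,Y'$ contractions. Setting $s_j=0$ in the first case, we have $\sum_js_j=1$, and the Schatten norms satisfy $\|Z_j\|_{1/s_j}\le\Phi^{s_j}$.

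Expand $\tilde E_\alpha$ in matrix units. Each term becomes a bounded number of products of entries of $Z_1,\dots,Z_h$. Group the indices $\alpha$ according to the difference $p'-p\ge0$ of their positions. Within one group, and for a fixed term of the expansion, the entries taken from $Z_j$ lie in distinct rows and distinct columns, each being used at most twice. Their $\ell^{1/s_j}$ norm is therefore at most $2\|Z_j\|_{1/s_j}$. By Hölder's inequality,
$$\sum_{\alpha\text{ in one group}}|\partial_\alpha^h\Phi|\le C(\beta K)^h\Phi,\qquad\sum_\alpha|\partial_\alpha^h\Phi|\le CN(\beta K)^h\Phi.\tag{A.1}$$

Let $W_s=\sqrt s\,W+\sqrt{1-s}\,G$, with $W$ and $G$ independent. Then
$$\frac d{ds}\mathbb E\Phi(W_s)=\frac1{2\sqrt N}\sum_\alpha\mathbb E\Big[\Big(\frac{\xi_\alpha}{\sqrt s}-\frac{g_\alpha}{\sqrt{1-s}}\Big)\partial_\alpha\Phi(W_s)\Big].$$
For a centered variable $\xi$ with cumulants $\kappa_j$ and bounded fifth moment, Taylor's formula at $0$ gives
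$$\mathbb E\,\xi f(\xi)=\sum_{h=1}^3\frac{\kappa_{h+1}}{h!}\mathbb Ef^{(h)}(\xi)+O\Big(\mathbb E\Big[(1+|\xi|)^5\sup_{|x|\le|\xi|}|f^{(4)}(x)|\Big]\Big).$$
Apply this to each $\xi_\alpha$, and Gaussian integration by parts to each $g_\alpha$. The second derivatives cancel, except for the diagonal indices, which form a single group.

By (A.1), changing $\xi_\alpha$ by $x$ multiplies $\Phi$ by at most $e^{C\beta K|x|/\sqrt N}$. Because the entries have exponential moments, the remainder for each $\alpha$ contributes at most $CN^{-5/2}(\beta K)^5\,\mathbb E\Phi(W_s)$. Using (A.1) for the other terms, we get
$$\Big|\frac d{ds}\log\mathbb E\Phi(W_s)\Big|\le C\Big(\frac{(\beta K)^2}N+\frac{(\beta K)^3}{\sqrt N}+\frac{(\beta K)^4}N+\frac{(\beta K)^5}{\sqrt N}\Big)\le CN^{-1/4}.$$
Integrate over $s\in[0,1]$. $\square$

## Appendix B

In (B1)–(B3), $W$ is admissible and $\delta'>0$ is arbitrary. The estimates are uniform for a given $C_0$. In case (W), $W$ is a generalized Wigner matrix up to a factor $1+O(1/N)$.

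**(B1) Rigidity** [BEKYY, Section 2]. W.o.p., for all $i$,
$$|\lambda_i(W)-\gamma_i|\le N^{-2/3+\delta'}\min(i,n+1-i)^{-1/3}.$$
In particular, w.o.p. $\Omega(W)$ holds and $\|W\|\le3$. Also $\mathbb E\sum_i(\lambda_i-\gamma_i)^2\le N^{-1+\delta'}$ for large $N$.

**(B2) Resolvent entries.** Let $\mathcal B$ be a compact interval in the interior of the limiting support. W.o.p., all entries of $(x+\mathrm i/N-W)^{-1}$ are bounded by $N^{\delta'}$ for all $x\in\mathcal B$. This follows from the spectral decomposition, (B1), and the delocalization theorems of [BEKYY, Section 2]. These bound the coordinates of the eigenvectors, and of the left and right singular vectors, by $N^{-1/2+\delta''}$ w.o.p., for every $\delta''>0$.

**(B3) Small gaps.** For every $\kappa>0$,
$$\mathbb E\,\#\{i\in[\kappa n,(1-\kappa)n]:\lambda_{i+1}-\lambda_i\le N^{-1-\delta'}\}=o(N).$$
In case (R) this follows from the gap theorem of [TV2]. In case (W) it follows from gap universality [EY, Theorem 2.2], since the limiting GOE and GUE gap distributions have no atom at $0$.

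**(B4) Haar concentration** [Me, Chapter 5]. A function on $\mathbb G_N$ or $\mathbb G_n\times\mathbb G_N$ which is $1$-Lipschitz for the Hilbert–Schmidt norm deviates from its mean by more than $s$ with probability at most $2e^{-c_1Ns^2}$.

**(B5) Gaussian matrices.** The following are consequences of Gaussian concentration [AGZ], combined with (B1) and with the Bai–Yin theorem.

- Outside probability $e^{-N^{1/3}}$, $\|G\|\le3$ and both $\Omega(G)$ and $\Omega(\sqrt{1-\tau}\,G)$ hold.
- Let $q/p$ converge in $]0,1]$, and fix $s>0$. The singular values of a $p\times q$ Gaussian matrix with entries of variance $1/p$ lie within $s$ of $[1-\sqrt{q/p},\,1+\sqrt{q/p}]$, outside probability $e^{-c_1p}$.

## References

[An] G. W. Anderson. Convergence of the largest singular value of a polynomial in independent Wigner matrices. *Ann. Probab.* 41, 2013.

[AGZ] G. W. Anderson, A. Guionnet and O. Zeitouni. *An Introduction to Random Matrices.* Cambridge University Press, 2010.

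[BGL] D. Bakry, I. Gentil and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.

[BES] Z. Bao, L. Erdős and K. Schnelli. Equipartition principle for Wigner matrices. arXiv:2008.07061.

[BPZ] Z. Bao, G. Pan and W. Zhou. Universality for a global property of the eigenvectors of Wigner matrices. arXiv:1211.2507.

[BC] S. T. Belinschi and M. Capitaine. Spectral properties of polynomials in independent Wigner and deterministic matrices. *J. Funct. Anal.* 273, 2017.

[BG] F. Benaych-Georges. Eigenvectors of Wigner matrices: universality of global fluctuations. arXiv:1104.1219.

[BL] L. Benigni and P. Lopatto. Quantitative eigenvector universality for generalized Wigner matrices. arXiv:2606.06419.

[BEKYY] A. Bloemendal, L. Erdős, A. Knowles, H.-T. Yau and J. Yin. Isotropic local laws for sample covariance and generalized Wigner matrices. *Electron. J. Probab.* 19, 2014.

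[BY] P. Bourgade and H.-T. Yau. The eigenvector moment flow and local quantum unique ergodicity. *Comm. Math. Phys.* 350, 2017.

[BvH] T. Brailovskaya and R. van Handel. Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.* 34, 2024.

[Ca] M. Capitaine. Limiting eigenvectors of outliers for spiked Information-Plus-Noise type matrices. arXiv preprint, 2017.

[CES] G. Cipolloni, L. Erdős and D. Schröder. Eigenstate thermalization hypothesis for Wigner matrices. *Comm. Math. Phys.* 388, 2021.

[CM] B. Collins and C. Male. The strong asymptotic freeness of Haar and deterministic matrices. *Ann. Sci. Éc. Norm. Supér.* 47, 2014.

[EY] L. Erdős and H.-T. Yau. Gap universality of generalized Wigner and β-ensembles. *J. Eur. Math. Soc.* 17, 2015.

[EYY] L. Erdős, H.-T. Yau and J. Yin. Universality for generalized Wigner matrices with Bernoulli distribution. *J. Comb.* 2, 2011.

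[HT] U. Haagerup and S. Thorbjørnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. *Ann. of Math.* 162, 2005.

[JK] D. Jekel and S. Kunnawalkam Elayavalli. Upgraded free independence phenomena for random unitaries. arXiv:2404.17114.

[KY] A. Knowles and J. Yin. Eigenvector distribution of Wigner matrices. *Probab. Theory Related Fields* 155, 2013.

[Le] F. Lehner. Computing norms of free operators with matrix coefficients. *Amer. J. Math.* 121, 1999.

[Ma] C. Male. The norm of polynomials in large random and deterministic matrices. *Probab. Theory Related Fields* 154, 2012.

[MY] J. Marcinek and H.-T. Yau. High dimensional normality of noisy eigenvectors. *Comm. Math. Phys.* 395, 2022.

[Me] E. Meckes. *The Random Matrix Theory of the Classical Compact Groups.* Cambridge University Press, 2019.

[Pi] G. Pisier. A simple proof of a theorem of Kirchberg and related results on $C^*$-norms. *J. Operator Theory* 35, 1996.

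[Si] J. W. Silverstein. Weak convergence of random functions defined by the eigenvectors of sample covariance matrices. *Ann. Probab.* 18, 1990.

[TV1] T. Tao and V. Vu. Random matrices: universal properties of eigenvectors. *Random Matrices Theory Appl.* 1, 2012.

[TV2] T. Tao and V. Vu. Random covariance matrices: universality of local statistics of eigenvalues. *Ann. Probab.* 40, 2012.
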